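# The Sacks density theorem is not provable from $\Sigma_1$ induction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a model of $I\Sigma_1$ with a maximal incomplete c.e. degree. We also construct a model of $I\Sigma_1+\neg B\Sigma_2$ whose c.e. degrees are dense. So the strength of the Sacks density theorem lies strictly between $I\Sigma_1$ and $B\Sigma_2$. In contrast, $I\Sigma_1$ proves the full Robinson splitting theorem. That theorem becomes unprovable if lowness is weakened to the classically equivalent condition that the jump is $\Delta_2$.

## 1. Introduction

Sacks [12] proved that the c.e. degrees are dense. Robinson [11] proved that if $\mathbf c<\mathbf b$ are c.e. and $\mathbf c$ is low, then $\mathbf b$ is the join of two incomparable c.e. degrees above $\mathbf c$. The best known results on the induction these theorems need are as follows.

- Mytilinaios [9] proved the Sacks splitting theorem in $I\Sigma_1$.
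- Groszek, Mytilinaios and Slaman [2] proved the density theorem in $B\Sigma_2$.
- Liu, Peng and Sun [7] proved Robinson's theorem in $B\Sigma_2$, and in $I\Sigma_1$ when $\mathbf c$ is superlow.

Whether $I\Sigma_1$ proves the density theorem has remained open. In [7, §5] it is asked whether $I\Sigma_1$ proves even *upper density*, the statement that there is a c.e. degree strictly between any incomplete c.e. degree and $\mathbf 0'$. It is also asked there whether $I\Sigma_1$ proves Robinson's theorem. We answer all three questions.

**Theorem A.** *There is a countable model of $I\Sigma_1$ with a maximal incomplete c.e. degree. The model can be chosen to satisfy any given $\Sigma_4$ sentence consistent with $B\Sigma_2$.*

By compactness, upper density does not follow even from $I\Sigma_1$ together with all true $\Sigma_4$ sentences. This is optimal, since $B\Sigma_2$ is $\Pi_4$-axiomatizable. It also contrasts with $\alpha$-recursion theory, where density holds at every admissible ordinal [13].

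**Theorem B.** *There is a model of $I\Sigma_1+\neg B\Sigma_2$ in which the c.e. degrees are dense.*

**Theorem C.** *$I\Sigma_1$ proves Robinson's splitting theorem.*

As usual in this subject (see [6]), $\le_T$ is setwise reducibility, since pointwise reducibility need not be transitive [3]. *Low* means $C'\le_T\emptyset'$. Call $C$ *weakly low* if $C'$ is only pointwise reducible to $\emptyset'$, that is, if $C'$ is $\Delta_2$. This is all that the classical finite injury proof of Robinson's theorem uses, but in $I\Sigma_1$ it does not suffice.

**Theorem D.** *There is a model of $I\Sigma_1$ in which a weakly low c.e. set has maximal incomplete c.e. degree. In particular, $\mathbf 0'$ does not split over it.*

**Sources of ideas.** Day and Reimann [1] proved that if $E$ is c.e. and $P$ has PA degree, then $E\le_T P$ or $\emptyset'\le_T E\oplus P$. Our main observation is that an oracle satisfying $\Sigma_1$ collection but not $\Sigma_1$ induction behaves as if it had PA degree over itself. We obtain such an oracle by carrying out the hyperimmune-free basis argument of Jockusch and Soare [4] in cofinal extensions.

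The starting models, and the phenomenon of incomplete non-hyperregular c.e. sets in arithmetic, go back to Groszek and Slaman [3]. Section 6 uses Sacks's strategies and Lachlan's true stages. Section 7 uses Robinson's guessing method and Shore's blocking as adapted in [9], and Theorem 7.1 has antecedents in [14]. The coding in Section 8 is inspired by the Posner–Robinson theorem [10] and Kumabe–Slaman forcing [15].

## 2. Preliminaries

### Computability in a model

Let $M\models I\Sigma_1$. Parameters are allowed, *finite* means coded in $M$, and $\omega$ is the standard cut. We freely use $B\Sigma_1$, the least number principles $L\Sigma_1$ and $L\Pi_1$, and the recursion theorem. Over $PA^-$, $L\Sigma_1$ is equivalent to $I\Sigma_1$ [5]. Codes of tuples are at least as large as their entries. A computation halting within $s$ steps has input, output and use below $s$.

For a c.e. set $A$, put
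$$S_A=\{(x,s): A{\restriction}x=A_s{\restriction}x\}.$$
By $I\Sigma_1$, $A$ *settles*: for each $x$ there is $s$ with $(x,s)\in S_A$. So $A{\restriction}x$ is a finite string. A *modulus* for $A$ is a total function whose graph is contained in $S_A$. A subset of $S_A$ is *cofinal* if its first coordinates are unbounded.

Let $C$ be c.e. A relation is *$C$-c.e.* if it has the form $\exists u\,V(x,C{\restriction}u)$ with $V$ c.e. This is the same as being $\Sigma_1$ in $(M,C)$; see [8]. We use the usual listings $W_e^C$ and $\Phi_e^C$. The suffix $[s]$ means "within $s$ steps, using the true oracle $C{\restriction}s$". Taking the first witness found uniformizes any $C$-c.e. relation by a partial $C$-computable function.

Put $C'=\{e:e\in W_e^C\}$ and $K=\emptyset'$. Every $C$-c.e. set is many-one reducible to $C'$, and the complement of $C'$ is not $C$-c.e. The $K$-c.e. sets are exactly the $\Sigma_2$ sets.

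We write $A\le_T C$ if the set of finite subsets of $A$ and the set of finite subsets of $M\setminus A$ are both $C$-c.e. For c.e. $A$, settling shows that each of the following is equivalent to $A\le_T C$:

- $x\mapsto A{\restriction}x$ is $C$-computable;
- $S_A$ is $C$-c.e.;
- $S_A$ has a cofinal $C$-c.e. subset;
- $A$ has a $C$-computable modulus.

If $C$ is weakly low, the complement of every $C$-c.e. relation is $\Sigma_2$. Such a $C$ is incomplete, since otherwise the complement of $C'$ would be $C$-c.e.

The set $C$ is *hyperregular* if every partial $C$-computable function with bounded domain has bounded range. It *satisfies collection* if collection holds for $C$-c.e. relations. Equivalently, whenever $[0,a)\subseteq W_e^C$, there is $s$ with $[0,a)\subseteq W_e^C[s]$.

### Cofinal extensions

Write $M\preccurlyeq N$ if both are models of $I\Sigma_1$ and $M$ is a cofinal $\Sigma_1$-elementary substructure of $N$. Sets and functions given by indices in $M$ are interpreted in $N$ by the same indices.

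**Lemma 2.1.** *Let $M\preccurlyeq N$, and let $A,C$ be c.e. in $M$.*

1. *For $x\in M$, the string $C{\restriction}x$ is the same in both models. Every $C$-c.e. statement with parameters in $M$ is absolute.*
2. *$M$ is $\Sigma_2$-elementary in $N$.*
3. *If $A\le_T C$ in $M$, then $A\le_T C$ in $N$.*

*Moreover, the union of a chain $M_0\preccurlyeq M_1\preccurlyeq\cdots$ is a $\preccurlyeq$-extension of each $M_j$.*

*Proof.* (1) Membership in $S_C$ is $\Pi_1$, so the strings agree. Hence $[s]$-approximations are absolute for $s\in M$, and these stages are cofinal.

(2) Suppose $M\models\forall x\exists y\,\theta$ with $\theta$ bounded. For each $b\in M$ there is $d\in M$ with $\forall x<b\,\exists y<d\,\theta$. These bounded statements hold in $N$, so $N\models\forall x\exists y\,\theta$. The other direction follows from $\Sigma_1$-elementarity.

(3) Let $S_A=W_e^C$ in $M$. The inclusion $W_e^C\subseteq S_A$ is $\Pi_2$, so it holds in $N$. By (1), this subset is still cofinal.

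The union of a chain is a cofinal $\Sigma_1$-elementary extension of each $M_j$. The least element of a $\Sigma_1$ set in $M_j$ remains least, so the union satisfies $L\Sigma_1$. ∎

Let $P$ be finite and let $\mathcal U$ be an ultrafilter on the algebra of finite subsets of $P$. Let $\mathrm{Ult}(M,\mathcal U)$ consist of the classes $[h]$, modulo $\mathcal U$, of finite functions $h:P\to M$.

**Lemma 2.2.** *Łoś's theorem holds for $\Sigma_1$ formulas, and $M\preccurlyeq\mathrm{Ult}(M,\mathcal U)$.*

*Proof.* Given a $\Sigma_1$ formula, $I\Sigma_1$ bounds the least witnesses for all $y\in P$ that have a witness. So witnesses can be chosen by a finite function, and the usual proof of Łoś's theorem applies to bounded and $\Sigma_1$ formulas. This gives $\Sigma_1$-elementarity and $PA^-$. Cofinality follows from $[h]\le\max h$.

Suppose $\varphi([g],[h])$ holds, with $\varphi\in\Sigma_1$. The set $\{(y,x):y\in P,\ x\le g(y),\ \varphi(x,h(y))\}$ is finite. Taking the least $x$ for each $y$ gives a finite function that represents the least solution of $\varphi(x,[h])$. So $L\Sigma_1$ holds. ∎

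By Lemma 2.1(1), Łoś's theorem also applies to $[s]$-approximations of $C$-c.e. relations, for $s\in M$.

## 3. A criterion for maximality

**Theorem 3.1** ($I\Sigma_1$). *Suppose the c.e. set $C$ satisfies collection and is not hyperregular. Then every c.e. set $E$ satisfies $E\le_T C$ or $K\le_T E\oplus C$.*

*Proof.* Let $f$ be partial $C$-computable, with domain contained in $[0,a)$ and unbounded range. Put $Q=[0,a)^2$ and $V=(\operatorname{dom}f)^2$. So $V$ is a $C$-c.e. subset of $Q$.

For c.e. $A$ and $u=(i,j)\in V$, let $t_A(u)$ be the first stage after $f(j)$ at which a number below $f(i)$ enters $A$. Put $t_A(u)=\infty$ if there is none, and let
$$Y_A=\{u\in V:t_A(u)=\infty\}=\{(i,j)\in V:(f(i),f(j))\in S_A\}.$$
Since $f$ has unbounded range, for c.e. $X\ge_T C$ we have
$$A\le_T X\iff Y_A\text{ is }X\text{-c.e.}\tag{1}$$

Call a finite set $Z\subseteq Q\times Q$ *bad* if there are $u,v\in V$ such that either

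- $t_E(u)<t_K(v)$ and $(u,v)\notin Z$, or
- $t_K(v)<t_E(u)$ and $(u,v)\in Z$.

Say that $Z$ is bad *by stage $s$* if there are such $u,v\in V[s]$ for which the smaller of the two times is at most $s$. This is decidable from $C{\restriction}s$. The finite set
$$\{(u,v)\in V[s]^2: t_E(u)\le s\text{ and }t_E(u)<t_K(v)\}$$
is not bad by stage $s$. The codes of subsets of $Q\times Q$ are bounded. So if all these sets were bad, collection would make them all bad by one stage, which is impossible. Fix a finite $Z$ that is not bad.

*Case 1: for every $v\in Y_K$ there is $u\in Y_E$ with $(u,v)\in Z$.* If $v\in V\setminus Y_K$ and $u\in Y_E$, then $t_K(v)<t_E(u)$, so $(u,v)\notin Z$. Hence
$$Y_K=\{v\in V:\exists u\in Y_E\ (u,v)\in Z\}.$$
This set is $(E\oplus C)$-c.e., so $K\le_T E\oplus C$ by (1).

*Case 2: some $v\in Y_K$ has $(u,v)\notin Z$ for all $u\in Y_E$.* If $u\in V\setminus Y_E$, then $t_E(u)<t_K(v)$, so $(u,v)\in Z$. Hence $Y_E=\{u\in V:(u,v)\notin Z\}$, and $E\le_T C$ by (1). ∎

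## 4. The starting model

Call a nonstandard $M\models I\Sigma_1$ *listed* if it has a total computable function $\pi(n,s)$ such that $\pi(n)=\lim_s\pi(n,s)$ exists for every $n\in\omega$, and $M=\{\pi(n):n\in\omega\}$.

**Lemma 4.1.** *Let $N\models I\Sigma_1$, and let $\bar d$ be a tuple from $N$ with a nonstandard entry. Suppose $N\models\forall x\exists y\,\psi(x,y,\bar d)$ with $\psi\in\Pi_1$. Then $N$ has a listed $\Sigma_1$-elementary substructure containing $\bar d$ and satisfying $\forall x\exists y\,\psi$.*

*Proof.* In $N$, let $\nu(e,x)$ be the least $z$ with $\langle z,x\rangle\in W_e$, or $0$ if there is none. Let $g(x)$ be the least $y$ with $\psi(x,y,\bar d)$. Let $M$ be the closure of $0,1,\bar d$ under $+$, $\times$, pairing, $\nu$ and $g$.

Then $M$ contains the least element of every nonempty set that is $\Sigma_1$-definable in $N$ from parameters in $M$. So $M$ is $\Sigma_1$-elementary in $N$ and satisfies $L\Sigma_1$. Closure under $g$ gives $\forall x\exists y\,\psi$.

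Over $I\Sigma_1$, the graphs of $\nu$ and $g$ are Boolean combinations of $\Sigma_1$ relations. So these functions are absolute, and in $M$ they are total and $K$-computable. Running their programs for $s$ steps with oracle $K_s$, with default output $0$, gives computable approximations that converge pointwise.

Let $\pi(n,s)$ be the value of the $n$th closed term in the generators, evaluated with these stage $s$ approximations. External induction on standard terms shows that $\pi$ is as required. ∎

**Lemma 4.2.** *A listed model does not satisfy $B\Sigma_2$.*

*Proof.* Let $c$ be nonstandard. For each $x\le c$ there are $n<c$ and $s$ with $\forall t\ge s\ \pi(n,t)=x$. Under $B\Sigma_2$, one $s$ would work for all $x\le c$. Then $n\mapsto\pi(n,s)$ would take $c+1$ values on $[0,c)$, contradicting the finite pigeonhole principle. ∎

**Proposition 4.3.** *A listed model $M$ has a weakly low c.e. set $C$ and a partial $C$-computable function $r$ that maps $\omega\cap\operatorname{dom}r$ onto $M$. In particular, $C$ is incomplete and not hyperregular.*

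*Proof.* Fix a nonstandard $c$. We maintain a *state* $\sigma\in2^c$, initially all zeros, and a finite set of *markers*, each labelled by a string of length less than $c$. Put $0$ into $C$. Let $C_s$ be the set enumerated before stage $s$.

At stage $s>0$, find the least $n<c$, if any, such that either

- (i) $\pi(n,s)\ne\pi(n,s-1)$, or
- (ii) $\sigma(n)=0$, and program $\pi(n,s)$ with oracle $C_s$ halts on its own index within $s$ steps.

If there is such an $n$, an *event of level $n$* occurs, as follows.

- If (i) holds, we *reset*. Remove all markers whose labels extend $\sigma{\restriction}n$, and put them into $C$. Change the state to $(\sigma{\restriction}n)0\cdots0$.
- Otherwise we *act*. Make $s$ a marker with label $\sigma{\restriction}n$. Change the state to $(\sigma{\restriction}n)10\cdots0$.

Whether or not an event occurs, put $s$ into $C$ unless it has just become a marker.

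For a label $\rho$, let $\rho^*=\rho10\cdots0\in2^c$. By induction on stages, the strings $\rho^*$ increase strictly in lexicographic order along the current markers, and none exceeds the current state. Indeed, an action strictly increases the state, and a reset removes exactly the markers whose $\rho^*$ exceeds the new state. In particular, current markers have distinct labels.

Suppose we act at level $n$ at stage $s$, and no later event has level $\le n$. Then the state never falls below its value at the end of stage $s$. So no marker $\le s$ is removed later, and
$$s\notin C,\qquad C{\restriction}s=C_s{\restriction}s.\tag{2}$$

Call $(n,s)$ *final* if $n<c$ and no event of level $\le n$ occurs after stage $s$. This is a $\Pi_1$ condition. We claim that for final $(n,s)$,
$$\pi(n,s)\in C'\iff\sigma(n)=1\text{ at the end of stage }s.$$
If the bit is $1$, the last event of level $\le n$ was an action of level $n$. The value of $\pi(n,\cdot)$ has not changed since then, and (2) preserves the computation. If the bit is $0$ and $\pi(n,s)\in C'$, then (ii) holds at all large stages, contradicting finality.

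Every $n\in\omega$ belongs to a final pair, by external induction. Once lower levels are quiet and $\pi(n,\cdot)$ has settled, at most one more event of level $n$ occurs. So $e\notin C'$ if and only if some final $(n,s)$ has $\pi(n,s)=e$ and $\sigma(n)=0$ at the end of stage $s$. This is $\Sigma_2$, so $C$ is weakly low.

Let $f(\rho)$ be the unique number outside $C$ that received the label $\rho$, if there is one. Then $f$ is partial $C$-computable. Given $x$, choose $e\in C'$ above $x$ by padding, and choose $n\in\omega$ with $\pi(n)=e$. The last action of level $n$ occurs after stage $e$. By (2), it creates a permanent marker, whose label has length $n$.

So $f$ is unbounded on standard strings. Put $r(\langle\rho,n\rangle)=\pi(n,f(\rho))$. ∎

## 5. Proof of Theorem A

We now add collection while keeping $C$ incomplete.

**Lemma 5.1.** *Let $M\models I\Sigma_1$ be countable and let $C$ be c.e. and incomplete. Suppose that $[0,a)\not\subseteq W_e^C[s]$ for every $s\in M$. Then there is a countable $N\succcurlyeq M$ in which $C$ is incomplete and $[0,a)\not\subseteq W_e^C$.*

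*Proof.* A *tower* is a total $C$-computable sequence $(P_s)_{s\in M}$ of nonempty finite subsets of $[0,a)$, decreasing under inclusion. Start with the tower $P_s^0=[0,a)\setminus W_e^C[s]$. Externally, list the finite functions $[0,a)\to M$ as $(h_k)_{k\in\omega}$.

Given the tower $P^k$, define
$$Q^x_s=\{y\in P^k_s:\Phi^C_{h_k(y)}(x)[s]\uparrow\}.$$

- (a) If $Q^x$ is a tower for some $x\in M$, choose such an $x$ and put $P^{k+1}=Q^x$.
- (b) Otherwise put $P^{k+1}=P^k$. Searching for an empty $Q^x_s$ gives a total $C$-computable function $b_k$ in $M$ with $Q^x_{b_k(x)}=\emptyset$ for all $x$.

The sets $P^k_s$ are nonempty and decrease in both indices. Let $\mathcal U$ be an ultrafilter containing them all, and let $N=\mathrm{Ult}(M,\mathcal U)$. The element $[\mathrm{id}]<a$ lies outside $W_e^C[s]$ for all $s\in M$, so it lies outside $W_e^C$.

Suppose $\Phi^C_{[h_k]}$ is a modulus for $K$ in $N$. In case (a) it diverges at the chosen $x$, by Łoś's theorem and cofinality. So case (b) applies.

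For each $x\in M$, since $P^k_{b_k(x)}\in\mathcal U$, the computation $\Phi^C_{[h_k]}(x)$ halts within $b_k(x)$ steps. Its value is therefore below $b_k(x)$. So $(x,b_k(x))\in S_K$ in $N$, and hence in $M$. Thus $b_k$ is a $C$-computable modulus for $K$ in $M$, a contradiction. ∎

**Theorem 5.2.** *Let $M\models I\Sigma_1$ be countable, and let $C$ be c.e., incomplete and not hyperregular. Then $C$ has maximal incomplete c.e. degree in some countable $N\succcurlyeq M$.*

*Proof.* Build a chain $M=M_0\preccurlyeq M_1\preccurlyeq\cdots$ of countable models, with union $N$. By bookkeeping, consider each pair $(a,e)$ from $N$ at some step $j$ with $a,e\in M_j$. At that step apply Lemma 5.1 if its hypothesis holds, and otherwise put $M_{j+1}=M_j$.

By Lemma 2.1, each pair $(a,e)$ satisfies in $N$ either $[0,a)\subseteq W_e^C[s]$ for some $s$, or $[0,a)\not\subseteq W_e^C$. So $C$ satisfies collection in $N$.

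If $\Phi_e^C$ were a modulus for $K$ in $N$, Lemma 2.1(1) would make it one in any $M_j$ containing $e$. So $C$ is incomplete. A witness to non-hyperregularity in $M$ keeps its bounded domain and, by cofinality, its unbounded range. Now apply Theorem 3.1. ∎

*Proof of Theorem A.* Let $\chi=\exists d\,\forall x\,\exists y\,\psi_0$, with $\psi_0\in\Pi_1$, hold in a nonstandard model of $B\Sigma_2$. Fix a witness $d$. Let $\psi(x,y)$ be
$$\forall x'<x\ \exists y'<y\ \psi_0(x',y',d).$$
Over $I\Sigma_1$ this is equivalent to a $\Pi_1$ formula, and $B\Sigma_2$ gives $\forall x\exists y\,\psi$.

Apply Lemma 4.1, Proposition 4.3 and Theorem 5.2 in turn. The true instances $\psi(x,y)$ of the listed model persist to its cofinal extension, so the extension satisfies $\chi$. ∎

**Remark.** Density also fails for pointwise reducibility. For c.e. $X$, let $\widehat X$ be the c.e. set of finite sets that meet $X$. Then $\widehat X\equiv_T X$, and $\widehat X$ is pointwise reducible to a c.e. set $Y$ exactly when $X\le_T Y$. In our model, $\widehat C$ is therefore pointwise strictly below $\widehat K$, with no c.e. set strictly between them.

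## 6. Density without $B\Sigma_2$

Theorem B follows from Lemmas 4.1 and 4.2 and the next result.

**Theorem 6.1.** *The c.e. degrees of every listed model are dense.*

*Proof.* Let $C<_T D$ be c.e. We build a c.e. set $A\le_T D$ with $A\not\le_T C$ and $D\not\le_T A\oplus C$.

Call $e$ a *steady reduction* of $X$ to $Y$ if $\Phi_e^Y(y)=X{\restriction}y$ for all $y$, and for each $z$ the computations for $y\le z$ have a common time bound. For c.e. sets, $X\le_T Y$ implies that a steady reduction exists: on input $y$, dovetail a given reduction on all inputs $\ge y$ and truncate the first output. So it suffices to meet the following requirements for $n\in\omega$.

- $R_{2n}$: $\pi(n)$ is not a steady reduction of $D$ to $A\oplus C$.
- $R_{2n+1}$: $\pi(n)$ is not a steady reduction of $A$ to $C$.

**True stages.** Let $\ell_s=\min((C_s\setminus C_{s-1})\cup\{s\})$ and $\sigma_s=C_s{\restriction}\ell_s$. Since $C$ settles, $\ell_s\to\infty$. A stage $t\le s$ is *alive at $s$* if $\sigma_t\subset C_s$. It is *true* if $\sigma_t\subset C$. True stages stay alive, and a stage that ceases to be alive never revives.

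If $t$ is alive at $s$, then $\ell_t\le\ell_s$, so $\sigma_t\subseteq\sigma_s$. Hence every stage alive at a true stage is true.

The true stages form a $C$-computable set. They are unbounded: the least number entering $C$ after a given stage enters at a true stage, and if no number enters, all later stages are true.

**Stage $s$.** First put into $A$ each $\langle k,p,x\rangle$, with $k$ odd and $x\le p<s$, such that:

- (a) $R_k$ acted at stage $p$, and $p$ is alive at $s$;
- (b) no $R_j$ with $j<k$ acted at a stage in $[p,s)$ that is alive at $s$;
- (c) $D_s{\restriction}x\ne D_p{\restriction}x$.

This defines $A_s$. Next, for each $k<s$, let $z(k,s)$ be the last stage before $s$ that is alive at $s$ and at which $R_k$ acted, or $0$ if there is none. Let $e=\pi(\lfloor k/2\rfloor,s)$. Then $R_k$ *acts* at $s$ if, for all $y\le z(k,s)$, within $s$ steps,
$$\Phi_e^{A_s\oplus\sigma_s}(y)=D_s{\restriction}y\quad(k\text{ even}),\qquad \Phi_e^{\sigma_s}(y)=A_s{\restriction}y\quad(k\text{ odd}).$$

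**Claim 1: $A\le_T D$.** Given $y$, use $D$ to find a true stage $s>y$ with $(y,s)\in S_D$. Suppose $\langle k,p,x\rangle<y$ satisfies (a)–(c) at a later stage. Then it satisfies (a) and (c) at $s$. It also satisfies (b) at $s$, because stages alive at $s$ stay alive. So it is already in $A_s$, and $(y,s)\in S_A$.

**Claim 2: for $k\in\omega$, $R_k$ acts at only boundedly many true stages.** We use external induction. Choose $s_0$ beyond all true action stages of the $R_j$ with $j<k$, and such that $\pi(\lfloor k/2\rfloor,s)$ has a constant value $e$ for $s\ge s_0$. Suppose the $C$-computable set $T$ of true stages after $s_0$ at which $R_k$ acts is unbounded. Then $z(k,t)\to\infty$ along $T$.

Let $k$ be even. Choose $s_1>s_0$ by which $A$ has settled on all $\langle j,p,x\rangle$ with $j<k$ and $x\le p\le s_0$. Let $t\in T$ exceed $s_1$. If $\langle j,p,x\rangle<t$ enters $A$ after $t$, then $p$ is alive at $t$, so $p$ is true. The choice of $s_1$ excludes $j<k$, and (b) excludes $j>k$. Since $j$ is odd, no such number enters, and $A{\restriction}t=A_t{\restriction}t$.

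Thus $\Phi_e^{A\oplus C}(y)=D_t{\restriction}y$ for all such $t$ and all $y\le z(k,t)$. Letting $t$ grow shows that this value is $D{\restriction}y$. So the pairs $(z(k,t),t)$ form a cofinal $C$-c.e. subset of $S_D$, a contradiction.

Let $k$ be odd. Then $\Phi_e^C(y)=A_t{\restriction}y$ for $t\in T$ and $y\le z(k,t)$. Letting $t$ grow gives $A\le_T C$. For $p\in T$ and $x\le p$, conditions (a) and (b) hold at every later true stage. Therefore
$$\langle k,p,x\rangle\notin A\iff(x,p)\in S_D.$$
Again $S_D$ has a cofinal $C$-c.e. subset, a contradiction. This proves Claim 2.

For $k\in\omega$, the number $z(k,s)$ is now constant on all large true stages. If $R_k$ failed, steadiness would make it act at all large true stages, contrary to Claim 2. Hence $C<_T A\oplus C<_T D$. ∎

## 7. Robinson's theorem in $I\Sigma_1$

**Theorem 7.1** ($I\Sigma_1$). *Every low c.e. set is hyperregular.*

*Proof.* Let $C$ be low, and hence weakly low.

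We first show that $C$ satisfies collection. Otherwise there is a $C$-computable function $t$, total on some $[0,a)$, with unbounded range. Let $X=\{e:\forall x\exists v\,\theta(e,x,v)\}$ be any $\Pi_2$ set. The relation
$$R(e,y)\iff\exists w\,\forall x<t(y)\,\exists v<w\ \theta(e,x,v)$$
is $C$-c.e. Let $g$ be a many-one reduction of $R$ to $C'$. By $B\Sigma_1$,
$$e\in X\iff\{g(e,y):y<a\}\subseteq C'.$$
By lowness, the right side is $\Sigma_2$. So every $\Pi_2$ set is $\Sigma_2$, which is false for the complement of $K'$.

Now suppose that $f$ is partial $C$-computable, with domain contained in $[0,a)$ and unbounded range. Let $H_e$ be the range of $\varphi_e\circ f$, where $\varphi_e$ is the $e$th partial computable function. At any stage, at most $a$ elements of $H_e$ have appeared. So collection gives $[0,a]\not\subseteq H_e$. By weak lowness there is a bounded formula $\eta$ with
$$x\notin H_e\iff\exists u\forall v\,\eta(e,x,u,v).$$

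Let $h(e,s)$ be the first coordinate of the least $\langle x,u\rangle\le s$ such that $\forall v\le s\,\eta(e,x,u,v)$, or $0$ if there is none. By $L\Pi_1$ there is a least pair satisfying $\forall v\,\eta$. By $B\Sigma_1$, all smaller pairs are refuted by a common stage. So $\lim_s h(e,s)$ exists and lies outside $H_e$.

By the recursion theorem, choose $e$ with $\varphi_e=h(e,\cdot)$. Since $f$ is unbounded, this limit equals $\varphi_e(f(i))$ for some $i$. It therefore lies in $H_e$, a contradiction. ∎

The next theorem includes the superlow case, since superlow c.e. sets are weakly low and hyperregular [7]. The proof makes one guess for a whole block of requirements, so it needs no bound on the number of wrong guesses.

**Theorem 7.2** ($I\Sigma_1$). *Let $B,C,D$ be c.e., with $C$ weakly low and hyperregular and $D\not\le_T C$. Then $B$ is the disjoint union of c.e. sets $A_0,A_1$ such that $D\not\le_T A_i\oplus C$ for $i=0,1$.*

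*Proof.* We enumerate a set of *offers* $(k,s,\sigma)$. An offer is *true* if $\sigma\subset C$. Uniformly in an index for the set of offers, weak lowness gives a bounded formula $\theta$ such that
$$\text{there is no true offer }(k,s,\sigma)\text{ with }s\ge n\iff\exists u\forall v\,\theta(k,n,u,v).\tag{3}$$
By the recursion theorem, the construction may use $\theta$.

Each $k\in M$ names a *block*, which protects $A_i$ for $i=k\bmod2$. The block has a bound $t_k$, a restraint $z_k$, and a finite list of *records* $(e,\tau,\sigma)$. *Initializing* it at stage $s$ empties the list and sets $t_k=z_k=s$. An index $e$ is *refuted* for the block at stage $s$ if one of the block's records $(e,\tau,\sigma)$ has $\sigma\subset C_s$ and $\tau\not\subset D_s$. We assume that at most one number enters $B$ at each stage.

**Stage $s$.** Initialize all blocks $k\ge s$. If $x$ enters $B$, find the least $k<s$ with $x<z_k$. Put $x$ into the set that block $k$ does not protect, and initialize all blocks above $k$. If there is no such $k$, put $x$ into $A_0$.

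Then treat each $k<s$ in turn, with $i=k\bmod 2$. A *candidate* is a triple $(e,\tau,\sigma)$ such that:

- $e<t_k$ and $e$ is not refuted;
- $\tau=D_s{\restriction}z_k$, $\sigma\subset C_s$ and $|\sigma|\le s$;
- $\Phi_e^{A_{i,s}\oplus\sigma}(z_k)=\tau$ within $s$ steps.

If there is a candidate, choose one with $\sigma$ shortest and make the offer $(k,s,\sigma)$. Search for the least $w\ge s$ such that
$$\sigma\not\subset C_w\quad\text{or}\quad\forall n,u\le s\ \exists v\le w\ \neg\theta(k,n,u,v).$$
If $\sigma\subset C_w$, the block *acts*: it records the candidate and sets $z_k=s$.

The search terminates. For a false offer, the first alternative eventually holds. For a true offer, the second eventually holds by (3) and $B\Sigma_1$, and the block acts. By $I\Sigma_1$, every stage is completed.

**Claim.** *If block $k$ is last initialized at stage $t$, then it acts only boundedly often, and no $e<t$ satisfies $\forall x\ \Phi_e^{A_i\oplus C}(x)=D{\restriction}x$.*

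Consider only records made after this initialization. Call a record *true* if $\sigma\subset C$. No number below the current $z_k$ enters $A_i$ after the initialization. So every true record satisfies
$$\Phi_e^{A_i\oplus C}(|\tau|)=\tau.\tag{4}$$

Call $e<t$ *spoiled* if it has a true record with $\tau\not\subset D$. The string $\tau$ agreed with $D$ when it was recorded, so any disagreement is eventually seen and is permanent. Thus being spoiled is $C$-c.e. By hyperregularity, there is a stage $s_1$ by which every spoiled index has such a record with its disagreement visible. Spoiled indices are refuted at all later stages. Hence every true record made after $s_1$ has $\tau\subset D$.

Suppose the block acts unboundedly often, so that $z_k\to\infty$. If its true offers were bounded, (3) would give $n,u$ with $\forall v\,\theta(k,n,u,v)$. The block could then not act after stage $\max(n,u)$. So it makes true offers, and hence true records, unboundedly often. The true records made after $s_1$ give a $C$-c.e. set of arbitrarily long initial segments of $D$. This contradicts $D\not\le_T C$.

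So the list of records and the restraint $z=z_k$ are eventually constant. Suppose some $e<t$ computes $x\mapsto D{\restriction}x$ from $A_i\oplus C$. Once $C{\restriction}z$ has settled, only true records can refute $e$, and by (4) none does. So for some fixed $u$, the triple $(e,D{\restriction}z,C{\restriction}u)$ is a candidate at all large stages. Once $C{\restriction}u$ has settled, a shortest candidate gives a true offer, and the block acts again. This contradiction proves the Claim.

If block $k$ is initialized only boundedly often, then so is block $k+1$. Indeed, at large stages block $k+1$ is initialized only when a number below the final $z_k$ enters $B$, and $B$ settles.

Given $e$, use $L\Sigma_1$ to find the least $k$ that is initialized after stage $e$. Then $k>0$, and block $k-1$ is initialized only boundedly often. So blocks $k$ and $k+1$ both have last initializations, and both occur after stage $e$. The Claim now shows that $e$ does not reduce $D$ to either $A_i\oplus C$. ∎

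*Proof of Theorem C.* Let $C<_T B$ be c.e. with $C$ low. By Theorem 7.1, Theorem 7.2 applies with $D=B$. Since $S_B=S_{A_0}\cap S_{A_1}$, we have $B\equiv_T A_0\oplus A_1$. So the degrees of $A_0\oplus C$ and $A_1\oplus C$ are strictly below $\deg B$ and join to it. They are therefore incomparable, and strictly above $\deg C$. ∎

## 8. A weakly low maximal degree

The proof of Theorem 7.1 shows that weak lowness and collection together imply hyperregularity. So Theorem 3.1 cannot give Theorem D. Instead we add the required reductions one at a time.

Fix indices for a c.e. set $C$ and a partial $C$-computable function $r$. Fix also a $\Sigma_2$ formula $\lambda(P)$ of the form $\exists P'\supseteq P\ \lambda_0(P')$. A countable nonstandard model $M\models I\Sigma_1$ containing the parameters is *suitable* if:

- (S1) $\lambda$ defines the set of finite sets disjoint from $C'$;
- (S2) for every nonstandard $m$, $r$ maps $[0,m)\cap\operatorname{dom}r$ onto $M$;
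- (S3) every $C$-c.e. set containing $\omega$ has a nonstandard element.

**Lemma 8.1.** *For some $C,r,\lambda$ there is a suitable model.*

*Proof.* By the low basis theorem [4] and the effective completeness theorem, some nonstandard $N\models PA$ has an elementary diagram $Z$ of low degree. Let $M\subseteq N$ be the model constructed in Lemma 4.1, with trivial $\psi$. Proposition 4.3 gives $C,r,\lambda$ satisfying (S1) and (S2).

Externally, $M$ is a $Z$-c.e. subset of $N$, and it is $\Sigma_1$-elementary. So every $\Sigma_2$-definable subset of $M$ is $Z$-c.e.

If (S3) failed, $\omega$ would be $C$-c.e., and so $M\setminus\omega$ would be $\Sigma_2$. A standard program really diverges exactly when, in $M$, it diverges or halts at a nonstandard step. The complement of the true halting set would then be $Z$-c.e., contradicting the lowness of $Z$. ∎

**Lemma 8.2.** *Let $M$ be suitable, and let $E\not\le_T C$ be c.e. Then $K\le_T E\oplus C$ in some suitable $N\succcurlyeq M$.*

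*Proof.* An *axiom* is a pair $(x,s)$, and its *height* is $x$. It is *sound* if
$$(x,s)\in S_E\ \Longrightarrow\ (x,s)\in S_K.$$
We will add a $C$-c.e. set of sound axioms containing a cofinal subset of $S_E$.

Write $X\sqsubseteq Y$ if $X\subseteq Y$ and all members of $Y\setminus X$ are sound. This relation is transitive. Put
$$\Gamma_{\langle i,z\rangle}=\{\alpha:r(i)\downarrow\text{ and }\langle z,\alpha\rangle\in W^C_{r(i)}\},$$
and let $\Gamma^b_y$ consist of the members of $\Gamma_y$ of height at least $b$.

A *condition with threshold $b$* is a finite function $g$ on $[0,k)^2$, with $k$ nonstandard, such that
$$\Gamma^b_{\langle i,z\rangle}\sqsubseteq\Gamma_{g(i,z)}\qquad\text{for all }i,z<k.$$
The pairing function on $[0,k)^2$ is a condition with threshold $0$. A condition $g'$ *extends* $g$ if $\operatorname{ran}g'\subseteq\operatorname{ran}g$.

Fix a condition $g$, with $k$ and $b$ as above. It has the following property.

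> $(*)$ For any uniformly $C$-c.e. family $(\Theta_z)_{z<k}$ of sets of axioms of height $\ge b$, there is $i<k$ with $\Theta_z\sqsubseteq\Gamma_{g(i,z)}$ for all $z<k$. The definition of the family may refer to $i$.

To see this, let $i(w)$ be the first $i<k$ found with $r(i)=w$. By (S2), this is a total $C$-computable function. Given families $\Theta^i_z$, the recursion theorem provides $w$ with $W_w^C=\{\langle z,\alpha\rangle:\alpha\in\Theta_z^{i(w)}\}$. Take $i=i(w)$.

Choose a nonstandard $l$ with $l^6\le k$. In the second argument of $g$, we code pairs or sextuples from $[0,l)$ by numbers below $k$. We also write $\Gamma_p$ for $\Gamma_{\langle i,z\rangle}$ when $p=(i,z)$.

**Claim 1.** *Let $d\ge b$, and let $\alpha$ be a sound axiom of height $\ge b$. Then $g$ has an extension $g'$ with threshold $d$ such that $\alpha\in\Gamma_y$ for all $y\in\operatorname{ran}g'$.*

Apply $(*)$ to $\Theta_p=\Gamma^d_p\cup\{\alpha\}$ for $p\in[0,l)^2$, and put $g'(p)=g(i,p)$.

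**Claim 2.** *For each $C$-c.e. relation $U(y,n)$, the condition $g$ has an extension $g'$ such that either*

- *(i) for some $n\in\omega$, $U(y,n)$ fails for all $y\in\operatorname{ran}g'$; or*
- *(ii) for some nonstandard $n$ and some $t$, $U(y,n)[t]$ holds for all $y\in\operatorname{ran}g'$.*

We define a family for $(*)$, indexed by $z=(n,p,q,p')$ with $n,q<l$ and $p,p'\in[0,l)^2$. The indices with fixed $(n,p,q)$ form a *team*. The team is *active* if $r(q)\downarrow$.

For an active team, put $d=\max(b,r(q))$. Let $t$ be the least stage, if any, at which $U(g(i,z),n)[t]$ holds for some member $z$. The least such member is the team's *nominee*. Each member $z=(n,p,q,p')$ enumerates into $\Theta_z$ the sets $\Gamma^d_{p'}[s]$ for all $s<t$, or for all $s$ if $t$ does not exist.

The nominee is *cleared* if $(d,t)\notin S_E$. Being cleared is $C$-c.e. Every axiom $(x,s)$ that a cleared nominee has enumerated in this way has $x\ge d$ and $s<t$. So the axiom lies outside $S_E$ and is sound.

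Let $z(n,p)$ be the first cleared nominee found among the teams $(n,p,q)$ with $q<l$. Call $n<l$ *complete* if, by some one stage, $z(n,p)$ has been found for all $p\in[0,n)^2$. If $n$ is complete, also enumerate $\Gamma_p^b$ into $\Theta_{z(n,p)}$ for each $p\in[0,n)^2$. This finishes the definition of the family, which is uniformly $C$-c.e. Fix $i$ as in $(*)$.

Suppose some active team $(n,p,q)$ with $n\in\omega$ has no nominee. Its members then have $\Theta_{(n,p,q,p')}=\Gamma^d_{p'}$. So $g'(p')=g(i,(n,p,q,p'))$ is a condition with threshold $d$, and it satisfies (i).

Otherwise, fix $n\in\omega$ and $p\in[0,n)^2$. The pairs $(d,t)$ of the active teams $(n,p,q)$ form a $C$-c.e. set, whose first coordinates are unbounded by (S2). Since $E\not\le_T C$, one of these pairs lies outside $S_E$. So $z(n,p)$ exists.

It follows that every standard $n$ is complete. By (S3), some nonstandard $n$ is complete. For this $n$, the function $g'(p)=g(i,z(n,p))$ on $[0,n)^2$ is finite, and
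$$\Gamma^b_p\sqsubseteq\Theta_{z(n,p)}\sqsubseteq\Gamma_{g'(p)}.$$
So $g'$ is a condition, and it satisfies (ii). This proves Claim 2.

**The extension.** Since $M$ is countable, we can choose an external sequence $g_0,g_1,\dots$ of successive extensions in which:

- Claim 2 is applied to every $C$-c.e. relation;
- for every $d\in M$, Claim 1 is applied with threshold at least $d$ and with some $\alpha\in S_E\cap S_K$ of height at least $d$.

Take an ultrafilter $\mathcal U$ on the finite subsets of $\operatorname{ran}g_0$ that contains every $\operatorname{ran}g_j$. Let $N=\mathrm{Ult}(M,\mathcal U)$ and $e=[\mathrm{id}]$.

Let $R(x,n)$ be $C$-c.e. with parameters in $M$, and let $a=[h]\in N$. Claim 2, applied to $R(h(y),n)$, gives:

> $(\dagger)$ If $N\models R(a,n)$ for all $n\in\omega$, then $N\models R(a,n)$ for some nonstandard $n\in M$.

When $R$ does not depend on $n$, taking $P=h[\operatorname{ran}g']$ gives:

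> $(\ddagger)$ If $N\models\neg R(a)$, then $a$ belongs in $N$ to a finite set $P\in M$ such that $M\models\forall x\in P\,\neg R(x)$.

**$N$ is suitable.** For (S3), apply $(\dagger)$ to the relation $n\in W_x^C$.

Applied to $n\le x$, $(\dagger)$ shows that each nonstandard element of $N$ lies above some nonstandard $m\in M$. For such $m$, the $C$-c.e. relation $\exists i<m\ r(i)=x$ holds for all $x\in M$. By $(\ddagger)$, it holds for all $x\in N$. This gives (S2).

The statement that $\lambda(P)$ implies $P\cap C'=\emptyset$ is $\Pi_2$, so it holds in $N$. Conversely, let $Q\in N$ be finite and disjoint from $C'$. By $(\ddagger)$, $Q$ belongs to a finite family from $M$ whose members in $M$ are all disjoint from $C'$. The union of this family satisfies $\lambda$ in $M$, and hence in $N$. By the form of $\lambda$, so does its subset $Q$. This gives (S1).

**The reduction.** Fix $t\in M$, and choose a stage in $M$ by which $E{\restriction}t$ and $K{\restriction}t$ have settled. With that stage as a parameter, soundness of axioms of height below $t$ is decided by the same algorithm in $M$ and $N$.

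If $y$ is in the range of a condition with threshold at least $t$, all members of $\Gamma_y[t]$ are sound, since they have height below $t$. By Łoś's theorem, all members of $\Gamma_e[t]$ are sound. By cofinality, all members of $\Gamma_e$ are sound.

Each axiom $\alpha$ used in Claim 1 lies in $\Gamma_e$. Otherwise $(\ddagger)$ would give a set in $\mathcal U$ disjoint from the range of the corresponding condition. So in $N$, $\Gamma_e\cap S_E$ is a cofinal $(E\oplus C)$-c.e. subset of $S_K$. Hence $K\le_T E\oplus C$. ∎

*Proof of Theorem D.* Starting from Lemma 8.1, build a $\preccurlyeq$-chain of suitable models. By bookkeeping, consider every c.e. index of the union at some step. If the corresponding set $E$ is not reducible to $C$ in the current model, apply Lemma 8.2.

By Lemma 2.1, the union satisfies $I\Sigma_1$, and each of its c.e. sets $E$ satisfies $E\le_T C$ or $K\le_T E\oplus C$. Both $\lambda(P)$ and $P\cap C'=\emptyset$ are absolute between the union and any model of the chain containing $P$. So (S1) holds in the union. There $C$ is weakly low, hence incomplete, and its degree is maximal among the incomplete c.e. degrees. ∎
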